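\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bc}{\mathbf c}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Sharp transition threshold below the Miles--Howard value]{Sharp transition threshold of Couette flow for 2D Boussinesq equations below the Miles--Howard value}
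\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev transition threshold of stratified Couette flow in $\T\times\R$ for every Richardson number $0<\gamma^2<\frac14$ and every fixed ratio of the viscosity $\nu$ to the thermal diffusivity $\mu$. With $\sigma=\sqrt{1/4-\gamma^2}$, the threshold is $\frac16+\frac\sigma3$ if $\nu=\mu$, and $\frac16+\sigma$ otherwise. Smaller perturbations undergo inviscid damping and enhanced dissipation. Larger ones can produce vorticity of order one when $\nu=\mu$. When $\nu\ne\mu$, they can start a chain of echoes that destroys inviscid damping. The jump at Prandtl number one comes from a cancellation in the nonlinearity, which unequal diffusivities break.
\end{abstract}

\maketitle

\section{Introduction}

We study the Boussinesq system in $\T\times\R$,
\begin{equation}
\pa_tV+V\cdot\nabla V+\nabla\pi=\nu\Delta V-(0,\rho),\qquad \pa_t\rho+V\cdot\nabla\rho=\mu\Delta\rho,\qquad \dv V=0,
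\end{equation}
for the velocity $V$, pressure $\pi$ and density $\rho$. The Prandtl number $\Pr=\nu/\mu\in(0,\infty)$ is fixed and $\nu\le\frac1{10}$. The stratified Couette flow $V_s=(y,0)$, $\rho_s=1-\gamma^2y$ is a steady solution with Richardson number $\gamma^2$. Writing $V=V_s+u$ and $\rho=\rho_s+\gamma^2\theta$ gives
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\pa_tu+y\pa_xu+(u_2,0)+u\cdot\nabla u+\nabla\tilde\pi=\nu\Delta u-(0,\gamma^2\theta),\qquad \dv u=0,\\
&\pa_t\theta+y\pa_x\theta+u\cdot\nabla\theta=\mu\Delta\theta+u_2,\qquad (u,\theta)|_{t=0}=(u_{in},\theta_{in}).
\end{aligned}\right.
\end{equation}
Solutions in $H^s$, $s$ large, are global by the usual energy estimates. Let $\omega=\pa_xu_2-\pa_yu_1$.

The threshold problem of Bedrossian, Germain and Masmoudi \cite{BGM} asks how large a perturbation can be, as a power of $\nu$, before stability is lost. A lower bound requires a definition of stability, and we use a weak one. Call $\alpha'$ \emph{admissible in $H^s$} if the solutions with $\|(u_{in},\theta_{in})\|_{H^s}\le\nu^{\alpha'}$ satisfy, uniformly in the data,
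\begin{itemize}
\item[(S1)] $\sup_{t\ge0}\|\nabla(u,\theta)(t)\|_{L^2}\to0$ as $\nu\to0$;
\item[(S2)] $\|u_2(t)\|_{L^2}\le C\la t\ra^{-c}\|(u_{in},\theta_{in})\|_{H^s}$ for small $\nu$, with some $C,c>0$ independent of $\nu$.
\end{itemize}
So the shear and the stratification must stay close to those of the steady flow, and inviscid damping must hold at some rate. The \emph{transition threshold} is the infimum of the admissible exponents.

For the Navier--Stokes equations, the upper bound $\frac12$ of Bedrossian, Vicol and Wang \cite{BVW} was lowered to $\frac13$ by Masmoudi and Zhao \cite{MZ} and by Wei and Zhang \cite{WZ}. For the Boussinesq system with $\gamma^2>\frac14$, the range of the Miles--Howard criterion \cite{Ho,Mi}, Zhai and Zhao \cite{ZZ} obtained $\frac12$. Knobel \cite{K} obtained $\frac13$ for $\nu=\mu$, and Ren and Wei \cite{RW} obtained $\frac13$ in $H^{2+}$ for an interval of Prandtl numbers around $1$. The case $\gamma=0$ is treated in \cite{DWZ,ZZi,NZ}, and small $\gamma$ in \cite{Z1}. All these results are upper bounds.

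For $0<\gamma^2<\frac14$, Yang and Lin \cite{YL} proved linear inviscid damping, with rates that deteriorate as $\gamma$ decreases. We know of no earlier determination of the nonlinear threshold in this range. As for instability, Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCD} proved growth of the vorticity in the inviscid problem with $\gamma^2>\frac14$. Echo chains, the main obstacle in \cite{BM}, were constructed for the Euler equations by Deng and Masmoudi \cite{DM}, and for linearized models in \cite{DZ,Z2}.

Let $0<\gamma^2<\frac14$, and put
\begin{equation}
\sigma=\sqrt{\tfrac14-\gamma^2},\qquad
\alpha=\begin{cases}\frac16+\frac\sigma3,&\Pr=1,\\[2pt] \frac16+\sigma,&\Pr\ne1.\end{cases}
\end{equation}
We write $P_0$ for the average in $x$, and $\phi_{\ne}=\phi-P_0\phi$.

\begin{theorem}[Stability]\label{th1}
There is an absolute constant $s_0$, and there are $c,C>0$ depending only on $\gamma$ and $\Pr$, with the following property. If
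\[
\epsilon:=\|(u_{in},\theta_{in})\|_{H^{s_0}}\le c\,\nu^\alpha|\log\nu|^{-1},
\]
then the solution of \eqref{eq} satisfies, for all $t\ge0$,
\begin{gather}
\|(u,\theta)\|_{L^2}\le C\epsilon,\qquad \|\nabla(u,\theta)\|_{L^2\cap L^\infty}\le C\epsilon\big(1+\la t\ra^{\frac12+\sigma}e^{-c\nu^{1/3}t}\big),\label{st1}\\
\|(u_1,\theta)_{\ne}\|_{L^2}+\la t\ra\|u_2\|_{L^2}\le C\epsilon\,\la t\ra^{-\frac12+\sigma}e^{-c\nu^{1/3}t}.\label{st2}
\end{gather}
\end{theorem}

\begin{theorem}[Instability]\label{th2}
Let $s\ge s_0$ and $0<\delta<\sigma/3$. There is $c>0$, depending on $\gamma,\Pr,s,\delta$, such that the following holds for all sufficiently small $\nu$.

(1) If $\Pr=1$, there are data with $\|(u_{in},\theta_{in})\|_{H^s}\le\nu^\alpha$ for which
\[
\|\omega(\nu^{-1/3})\|_{L^2}\ge c,\qquad \|\pa_y\theta(\nu^{-1/3})\|_{L^2}\ge c.
\]

(2) If $\Pr\ne1$, there are data with $\|(u_{in},\theta_{in})\|_{H^s}\le\nu^{\alpha-\delta}$ and a time $t_*\in[c\nu^{-1/3},\nu^{-1/3}]$ for which
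\[
\|u_2(t_*)\|_{L^2}\ge c\,\nu^{\alpha+2\delta}.
\]
\end{theorem}

Theorem \ref{th1} makes every $\alpha'>\alpha$ admissible. For $\alpha'<\alpha$, Theorem \ref{th2} contradicts (S1) if $\Pr=1$, and it contradicts (S2) if $\Pr\ne1$ and $\delta$ is taken small. Hence \emph{the transition threshold in $H^s$ equals $\alpha$ for every $s\ge s_0$.}

\begin{rmk}
For $\gamma^2>\frac14$, the hypothesis $\nu=\mu$ was relaxed in \cite{RW} at no cost in the exponent. Below $\frac14$ this is impossible: the threshold jumps by $2\sigma/3$ as soon as $\Pr\ne1$. For $\Pr=1$ the threshold is smaller than $\frac13$ throughout $0<\gamma^2<\frac14$, although the Miles--Howard condition fails.
\end{rmk}

\begin{rmk}
The two instabilities are different. In (1) the linear growth of the vorticity continues up to order one, as in \cite{BBCD}. In (2) the vertical velocity returns, at a late time, to almost the size of the initial perturbation. We make no claim about the later evolution. Our constants are not uniform as $\Pr\to1$ or $\gamma^2\to0,\frac14$.
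\end{rmk}

The proof rests on two cancellations. First, a wave passing its critical time displaces the fluid vertically, but the displacement is undone because density is transported. We remove this reversible effect by using a function of the density as the vertical coordinate. Such isopycnal coordinates are classical; see for instance \cite{BD}.

Second, at time distance $|\tau|$ from its critical time, the vorticity of a linear wave has two branches, of sizes $|\tau|^{1/2\pm\sigma}$. Outgoing waves settle on the upper branch. Incoming waves are dangerous on the lower one, where the passage amplifies them by $|\tau|^{2\sigma}$. The upper branch is described by $u_1+(\frac12-\sigma)\theta=0$, and \emph{the nonlinear terms preserve this relation to leading order}. Dissipation preserves it only if $\nu=\mu$. An echo at time $t\sim\nu^{-1/3}$ therefore gains a factor $\epsilon t^{1/2+\sigma}$ if $\Pr=1$, and $\epsilon t^{1/2+3\sigma}$ otherwise.

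Several tools are borrowed. We straighten the mean flow along its heat evolution as in \cite{BVW}. The multiplier $\cM_2$ below is of the type used in \cite{WZ,RW,K}. The idea of deducing instability from one Taylor coefficient of the solution map is familiar from \cite{BT}.

\smallskip
{\bf Notations.} Constants in $\lesssim$ and $\sim$ are independent of $\nu$ and $t$. We set $\la\cdot\ra=(1+|\cdot|^2)^{1/2}$, $k_+=\max(|k|,1)$, and
\[
a=\tfrac12+\sigma,\quad b=\tfrac12-\sigma,\quad T=\nu^{-1/3},\quad \Lambda=|\log\nu|,\quad \kappa=b(\mu-\nu).
\]
Thus $a+b=1$ and $ab=\gamma^2$. Let $p=2\sigma$ if $\Pr=1$ and $p=0$ otherwise, and let $\chi_*=T^{2\sigma-p}$. Then $\nu^{-\alpha}=\chi_*T^a$.

\section{Sketch of the proof of Theorems \ref{th1} and \ref{th2}}

\subsection{Isopycnal coordinates}
Let $\bar u(t,y)$ and $\bar\theta(t,y)$ solve $\bar u_t=\nu\bar u_{yy}$ and $\bar\theta_t=\mu\bar\theta_{yy}$. For Theorem \ref{th1} their initial values are $P_0u_{1,in}$ and $P_0\theta_{in}$. For Theorem \ref{th2} they vanish. Define $\beta(t,Y)$, $r(t,Y)$ and the coordinate $Y(t,x,y)$ by
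\[
\beta=-\bar u(t,Y+\beta),\qquad r=\beta-\bar\theta(t,Y+\beta),\qquad Y+r(t,Y)=y-\theta(t,x,y).
\]
This is a change of variables as long as $\|\pa_y\theta\|_{L^\infty}<1$. Put $\bc=(\beta_Y,r_Y,\beta_{YY},r_{YY},\beta_t/\nu,r_t/\nu)$. Composition estimates and the energy identity for the heat equation give
\begin{equation}\label{bg}
\mathfrak c(t):=\|\bc(t)\|_{H^{s_0-2}}\lesssim\|\pa_y(\bar u,\bar\theta)\|_{H^{s_0-1}}\lesssim\epsilon,\qquad \nu\int_0^\infty\mathfrak c^2\,dt\lesssim\epsilon^2.
\end{equation}
As functions of $(t,x,Y)$, let
\begin{gather*}
h=y-Y-\beta,\qquad q=y+u_1-Y,\qquad w=u_2,\qquad J=1+\beta_Y+h_Y,\\
f=q-ah,\qquad B=J(1-\omega)-1-ah_Y.
\end{gather*}
The functions $h,q,w,f,B$ vanish on the shear solution $u=(\bar u,0)$, $\theta=\bar\theta$. If $\bar u=\bar\theta=0$, then
\begin{equation}\label{dict}
h=\theta,\qquad f=u_1+b\theta,\qquad J\omega=bh_Y-B,\qquad J\pa_y\theta=h_Y.
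\end{equation}
On the new unknowns, $\nabla,\dv,\Delta$ act in $(x,Y)$, and $\{\phi,h\}=\phi_xh_Y-\phi_Yh_x$.

\begin{lemma}\label{lsys}
We have $P_0(w-qh_x)=0$ and
\begin{gather}
\left\{\begin{aligned}
&(\pa_t+Y\pa_x)h+qh_x=w+\mu\Delta h+\nu(\pa_Y\Phi_0+\Phi_1),\\
&(\pa_t+Y\pa_x)B+(qB)_x=-bf_x+a\beta_Yq_x+\gamma^2r_Yh_x+\nu\Delta B+\kappa\Delta h_Y+\nu\dv\Phi_2,
\end{aligned}\right.\label{sys}\\
f_Y-w_x=B+\{w,h\}+\beta_Yw_x,\qquad f_x+w_Y=bh_x-\{f,h\}-\beta_Yq_x.\label{ell}
\end{gather}
Each $\Phi_i$ is a convergent power series with coefficients independent of $\nu$. Its monomials have degree at least two and contain a factor other than $\bc$. In $\Phi_0,\Phi_1$ the factors are components of $\bc$ and $\nabla h$. In $\Phi_2$ they are components of $\bc,\nabla h,B$, and at most one factor $\nabla h$ or $B$ carries one further derivative. If $\Pr=1$, every monomial of $\Phi_2$ contains $B$ or $\bc$.
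\end{lemma}

\begin{proof}
Mark operators in $(x,y)$ by $E$. Then $\pa_y=J^{-1}\pa_Y$, $\pa_x^E=\pa_x-h_xJ^{-1}\pa_Y$, and
\[
J\Delta_E=\dv(G\nabla\,\cdot\,),\qquad G=\begin{pmatrix}J&-h_x\\-h_x&\Gamma\end{pmatrix},\qquad \Gamma=\frac{1+h_x^2}{J}.
\]
Incompressibility and the definition of $\omega$ read
\[
Jq_x-(1+q_Y)h_x+w_Y=0,\qquad J(1-\omega)=1+q_Y-Jw_x+h_xw_Y.
\]
These are \eqref{ell}, because $\{q,h\}=\{f,h\}$. The first identity also says that $\pa_Y(w-(Y+q)h_x)=-\pa_x((Y+q)J)$, whence $P_0(w-qh_x)=0$.

The material derivative is $D_t=\pa_t+(Y+q)\pa_x+d\,\pa_Y$. From $D_t(Y+r)=\mu\Delta_E(Y+r)$ we get
\[
d=\mu\Delta_EY+d',\qquad \Delta_EY=\frac{\Gamma_Y-h_{xx}}J,\qquad d'=\frac{\mu r_{YY}\Gamma/J-r_t}{1+r_Y}.
\]
So $D_ty=w$ is the first equation of \eqref{sys}, with dissipative terms $\mu(h_{xx}-\Gamma_Y)-Jd'-\beta_t$.

For any $\phi$ we have $JD_t\phi=(J\phi)_t+((Y+q)J\phi)_x+(dJ\phi)_Y$. Take $\phi=b-\omega$. Then $J\phi=b+B-a\beta_Y$ and $JD_t\phi=\gamma^2(1+r_Y)h_x+\nu J\Delta_E\phi$. Using $\gamma^2h_x-bq_x=-bf_x$ and $J\Delta_E(1/J)=\pa_Y\Delta_EY$, we obtain the second equation, with dissipative terms
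\begin{equation}\label{viscB}
\nu\dv\Big(G\nabla\frac{B-a\beta_Y}J\Big)-\pa_Y\big(d(B-a\beta_Y)+\kappa\Delta_EY+bd'-a\beta_t\big).
\end{equation}
In both equations the dissipative terms vanish for $h=B=0$, since the shear flow is a solution. Subtract this value and expand $1/J$ and $1/(1+r_Y)$. The only monomials in \eqref{viscB} containing neither $B$ nor $\bc$ come from $\kappa\Delta_EY$.
\end{proof}

We use the Fourier transform in the moving frame,
\[
\hat\phi(t,\zeta)=\frac1{2\pi}\iint e^{-ik(x-tY)-i\eta Y}\phi\,dxdY,\qquad \zeta=(k,\eta)\in\mathbb Z\times\R .
\]
Then $\pa_t+Y\pa_x$ becomes $\pa_t$, and $\nabla$ becomes $i\xi$, where $\xi=(k,m)$ and $m=\eta-kt$. For $k\ne0$ let $\tau=t-\eta/k$ and $\tau_-=\max(-\tau,0)$. Define
\begin{gather*}
L=\begin{cases}|\xi|=|k|\la\tau\ra,&k\ne0,\\ |\eta|+T,&k=0,\end{cases}\qquad
\chi=\begin{cases}\min(\la\tau_-\ra,T)^{2\sigma-p},&k\ne0,\\ \chi_*,&k=0,\end{cases}\\
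\lambda=\min(L/k_+,T),\qquad A_h=L^b,\qquad A_f=L^b\lambda^p,\qquad A_B=A_f/|\xi|.
\end{gather*}
Note that $1\le\chi\le\chi_*$, and that $\chi=1$ if $\Pr=1$. With $\sgn0=1$, our unknowns are
\[
Z=(Z_1,Z_2)=\big(A_h\hat h,\ i\sgn(k)A_B\hat B\big),\qquad F=A_f(\hat f,\hat w).
\]
We write \eqref{sys}--\eqref{ell} as $\pa_tZ=\mathcal LZ+\cN$, where $\mathcal L$ is the linearization with $\bc=0$. By Lemma \ref{lsys}, only the $\Phi_i$ contribute to $\cN$ at $k=0$.

\subsection{Three propositions}
Let $N$ be a large absolute constant and $s_0=3N$.

\begin{proposition}\label{p1}
There are $c_0,c_1>0$ and an energy $E(t)\sim\|W\chi Z\|_{L^2_\zeta}$, where $W=\la\zeta\ra^N+e^{c_0t/T}\one_{k\ne0}$, such that whenever $E(t)+\epsilon\le c_1\nu^\alpha/\Lambda$,
\[
\|WF\|_{L^2_\zeta}\lesssim E,\qquad \frac d{dt}E^2\lesssim\nu T^{4\sigma}\mathfrak c(t)^2E^2.
\]
\end{proposition}

For the other two propositions let $\bar u=\bar\theta=0$ and $0\le t\le T$. Given $g\ge1$ and $1\le\eta_0\le T$, set
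\begin{equation}\label{wX}
\begin{gathered}
\varpi_0=\la k\ra+|\eta|/\eta_0+\operatorname{dist}(\eta,\eta_0\mathbb Z),\qquad
\Upsilon_0(t)=T^{-b}\sum_{j\ne0,\ j'\in\mathbb Z}\la (j,j')\ra^{-3}\la t-j'\eta_0/j\ra^{-a},\\
\cA=\Big(g\exp\int_t^T\Upsilon_0\Big)^{|k|},\qquad K=|\xi|+T .
\end{gathered}
\end{equation}
Then $\Upsilon_0\gtrsim T^{-1}$ and $\int_0^T\Upsilon_0\lesssim1$. Define
\[
\|Z\|_X=\Big\|\varpi_0^N\Big(\sup_t\cA\chi|Z|+\int_0^T(\nu K^2+k_+\Upsilon_0)\cA\chi|Z|\,dt\Big)\Big\|_{L^1_\zeta},\qquad
\|Z\|_{in}=\|\varpi_0^N(\cA\chi Z)|_{t=0}\|_{L^1_\zeta}.
\]

\begin{proposition}\label{p2}
Let $R=c_2T^{-a}(1+\chi_*g^{-2})^{-1}$, with $c_2$ small. For complex data with $\|Z\|_{in}\le R$, the system \eqref{sys}--\eqref{ell} has a solution $(Z,F)\in X$ which is holomorphic in the data. If $Z_{lin}$ is the linear solution, then
\[
\|Z\|_X+\|F\|_X\lesssim\|Z\|_{in},\qquad \|Z-Z_{lin}\|_X\lesssim R^{-1}\|Z\|_{in}^2 .
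\]
If the data come from real $H^{s_0}$ data for \eqref{eq}, this solution corresponds to the solution of \eqref{eq}.
\end{proposition}

Fix $\phi(Y)\not\equiv0$ with $\hat\phi\ge0$ smooth, even and supported in $[-1,1]$. For an integer $n\ge5$ and $z\in\mathbb C^4$, we take the data
\begin{equation}\label{data}
h=(z_1e^{-ix}+z_2e^{ix})\phi(Y),\qquad B=\eta_0^b\big(z_3e^{i(nx+\eta_0Y)}+z_4e^{-i(nx+\eta_0Y)}\big)\phi(Y).
\end{equation}

\begin{proposition}\label{p3}
Let $\Pr\ne1$. There is $\iota\in(0,\frac14)$, depending on $n,\gamma,\Pr$, such that the following holds for $\eta_0=\iota T$ and small $\nu$. At time $t_*=(\eta_0-n)/4$, the coefficient $w^*$ of $z_1^{n-4}z_3$ in the Taylor expansion of $w$ satisfies
\[
\int_{|\eta-\eta_0|\le n}|\hat w^*(t_*,4,\eta)|\,d\eta\gtrsim_n\nu^{-(n-4)\alpha}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{th1}}
At $t=0$ we have $h=\theta_{in}(x,y)-\bar\theta(y-h)$ and $q=h+u_{1,in}(x,y)-\bar u(y-h)$, with $y=Y+O(\epsilon)$. Hence $h,f,w,B$ are $O(\epsilon)$ in $H^{N+2}$, while $P_0h$ and $\pa_Y^{-1}P_0B=P_0(f+wh_x)$ are $O(\epsilon^2)$. Thus $E(0)\lesssim\epsilon+T^a\epsilon^2\lesssim\epsilon$.

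Since $\|\nabla h\|_{L^\infty}\lesssim T^aE$, the coordinates stay regular while Proposition \ref{p1} applies. By \eqref{bg}, Gr\"onwall's inequality and $T^{4\sigma}\epsilon^2\le1$, a continuity argument gives $E(t)\lesssim\epsilon$ for all $t$. In particular,
\[
\|\la\zeta\ra^{N/2}(Z,F)\one_{k\ne0}\|_{L^2}\lesssim\epsilon e^{-ct/T}.
\]
For $k\ne0$ we have $\la t\ra/\la\zeta\ra\lesssim\la\tau\ra\le L\lesssim\la t\ra\la\zeta\ra$. So $(h,f,w)_{\ne}$ is $O(\epsilon\la t\ra^{-b}e^{-ct/T})$ and its gradient is $O(\epsilon\la t\ra^ae^{-ct/T})$, both in $L^2\cap L^\infty$. The zero modes and their gradients are $O(\epsilon)$. Since $u_1=q-h-\beta$ and $\theta=h+\beta-r$, this proves \eqref{st1}.

Let $Y_0(t,y)$ be the inverse of $Y\mapsto Y+\beta+P_0h$. Then $|Y-Y_0|\lesssim|h_{\ne}|$. So $\theta=y-Y-r$ and $u_1=Y+q-y$ differ from functions of $(t,y)$ by $O(|h_{\ne}|+|q_{\ne}|)$. This gives the bound for $(u_1,\theta)_{\ne}$.

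For $k\ne0$, \eqref{ell} gives
\[
|\hat w|\lesssim\la\tau\ra^{-1}L^{-b}|Z|+L^{-1}|\hat{\mathcal Q}|,\qquad \mathcal Q:=\big(\{w,h\}+\beta_Yw_x,\ \{f,h\}+\beta_Yq_x\big).
\]
The symbol $\xi_1\times\xi_2=\zeta_1\times\zeta_2$ of the bracket does not depend on $t$, and each term of $\mathcal Q$ contains a nonzero mode. Therefore $\|\la\zeta\ra\hat{\mathcal Q}\|_{L^2}\lesssim\epsilon^2\la t\ra^{-b}e^{-ct/T}$, which gives the required bound for $w_{\ne}$. Finally, $P_0w=P_0(fh_x)$ is $O(\epsilon^2\la t\ra^{-2b}e^{-2ct/T})$ in $L^2$, and $\epsilon\la t\ra^ae^{-ct/T}\lesssim1$. This proves \eqref{st2}. \qed

\subsection{Proof of Theorem \ref{th2}}
Take $z_1=z_2>0$ small and $z_3=z_4\ge0$ in \eqref{data}. The brackets in \eqref{ell} are divergences, so a Neumann series determines $(f,w)\in H^s$ at $t=0$. Through $y=Y+h$ and \eqref{dict} we obtain real data for \eqref{eq}, with $\dv u_{in}=0$ and
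\begin{equation}\label{size}
\|(u_{in},\theta_{in})\|_{H^s}\lesssim_{s,n}z_1+T^{s+1}z_3 .
\end{equation}

(1) Let $g=1$, $\eta_0=T$, $z_3=0$ and $z_1=c_3T^{-a}=c_3\nu^\alpha$. The linear system is \eqref{lin} below. For $\nu=\mu$ it has positive coefficients once the factor $\exp(-\nu\int L^2)$ is removed. This factor is $\gtrsim1$ for $k=1$, $|\eta|\le1$, $t\le T$. So the first component of $Z_{lin}(T,1,\eta)$ is $\gtrsim z_1\hat\phi(\eta)$.

By Proposition \ref{p2}, $\|Z-Z_{lin}\|_X\lesssim c_3z_1$. Take $c_3$ small. At $t=T$, the $L^1$ norm of $\widehat{h_Y}$ over $\{k=1,|\eta|\le1\}$ is then $\gtrsim T^az_1=c_3$, while that of $\hat B$ is $\lesssim T^bz_1\to0$. The Cauchy--Schwarz inequality and \eqref{dict} finish the proof.

(2) Let $g=\nu^{-\delta}\le T^\sigma$, so that $R\sim g^2\nu^\alpha$. Fix $n\ge5$ with $3\delta(n-1)\ge s+1$, and take $\eta_0$ from Proposition \ref{p3}. Constants may now depend on $n$. We have
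\[
\|Z\|_{in}\lesssim g(|z_1|+|z_2|)+g^n(|z_3|+|z_4|).
\]
Choose $z_1=c_3R/g$ and $z_3=c_3R/g^n$. For small $c_3$, Proposition \ref{p2} applies and the norm in \eqref{size} is at most $\nu^{\alpha-\delta}$.

The coefficient of $z^{\mathbf j}$, $\mathbf j\in\mathbb N^4$, is supported where $k=j_2-j_1+n(j_3-j_4)$ and $|\eta-(j_3-j_4)\eta_0|\le|\mathbf j|$. Hence $z_1^{n-4}z_3$ is the only monomial of degree at most $n-3$ that contributes on $\Sigma=\{k=4,\ |\eta-\eta_0|\le n\}$. By Cauchy's estimates, the terms of higher degree in $F$ have total $X$ norm $O(c_3^{n-2}R)$. Since $\cA\ge g^4$ on $\Sigma$,
\[
\|\hat w(t_*)\|_{L^1(\Sigma)}\ge c\,(z_1\nu^{-\alpha})^{n-4}z_3-Cc_3^{n-2}Rg^{-4}\ge(c'c_3^{n-3}-Cc_3^{n-2})Rg^{-4}.
\]
Fix $c_3$ small. Then $\|u_2(t_*)\|_{L^2}\gtrsim Rg^{-4}\sim\nu^{\alpha+2\delta}$. \qed

\section{Property of the multipliers}

\subsection{The linear part}
The linear part of \eqref{ell} gives
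\begin{equation}\label{linell}
\hat f=\frac{bk^2\hat h-im\hat B}{|\xi|^2},\qquad \hat w=\frac{bkm\hat h+ik\hat B}{|\xi|^2}.
\end{equation}
For $k\ne0$ put $\tilde Z=\la\tau\ra^{2\sigma}\lambda^{-p}Z_2$. Using $m=-k\tau$, we find that $\pa_tZ=\mathcal LZ$ is the system
\begin{equation}\label{lin}
\begin{aligned}
\pa_tZ_1&=\la\tau\ra^{-1-2\sigma}\tilde Z-\mu L^2Z_1,\\
\pa_t\tilde Z&=b^2\la\tau\ra^{2\sigma-3}Z_1-\nu L^2\tilde Z-\kappa L^2\tau\la\tau\ra^{2\sigma-1}Z_1 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lH}
There is a real symmetric matrix $\mathbf H(t,\zeta)\sim\chi^2\mathrm{Id}$ such that solutions of $\pa_tZ=\mathcal LZ$ satisfy
\[
\pa_t(\mathbf HZ\cdot\bar Z)\le-c\,(\nu|\xi|^2+T^{-1}\one_{k\ne0})\chi^2|Z|^2 .
\]
As a function of $\tau$ and of real $k$ with $|k|\ge1$, it satisfies $|k\pa_k\mathbf H|+|\la\tau\ra\pa_\tau\mathbf H|\lesssim\chi^2$.
\end{lemma}

\begin{proof}
Let $Q_2=|Z_1|^2+c|Z_2|^2$, with $c>0$ so small that $c\kappa^2\le\mu\nu$. The dissipative terms contribute at most $-c'\nu|\xi|^2|Z|^2$ to $\pa_tQ_2$. For $k=0$ there are no other terms, and we use $\chi^2Q_2$.

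For $k\ne0$ let $v=\nu k^2\la\tau\ra^3$. Then $\nu L^2=v/\la\tau\ra$, and $v\ge1$ when $\la\tau\ra\ge T$. We first find a form $Q\sim\chi^2|Z|^2$ with
\begin{equation}\label{Q}
\pa_tQ\le\la\tau\ra^{-1}\big(C\la\tau\ra^{-2\sigma}+C\min(v,1)-cv\big)\chi^2|Z|^2 .
\end{equation}
If $\Pr=1$, take $Q=|Z|^2$. Indeed $Z_2=\tilde Z$ for $\la\tau\ra\le T$, and the inviscid coefficients of $\mathcal L$ are always $O(\la\tau\ra^{-1})$.

If $\Pr\ne1$, put $Z_1'=Z_1+\frac{\tau}{2\sigma\la\tau\ra}Z_2$ and $Q_1=|Z_1'|^2+|Z_2|^2$. Without dissipation,
\[
\pa_tZ_1'=O(\la\tau\ra^{-3}|Z|),\qquad \pa_tZ_2=-2\sigma\tau\la\tau\ra^{-2}Z_2+O(\la\tau\ra^{-3}|Z|).
\]
The weight $\chi$ is nonincreasing in time, and it cancels the growth of $Z_2$ when $\tau<0$ and $\la\tau\ra\le T$. Take $Q=\chi^2(\varphi(v)Q_1+(1-\varphi(v))Q_2)$, where $\varphi$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The remaining errors are the dissipative terms where $v\le2$, the inviscid terms where $v\ge1$, and the derivative of $\varphi(v)$. Each is $O(\la\tau\ra^{-1}\min(v,1)\chi^2|Z|^2)$. This proves \eqref{Q}.

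Let $\mathbf H$ be the matrix of $e^{-\cM_1}Q$, where, with $v$ evaluated at $\tau'$,
\[
\cM_1=C_1\int_0^\tau\Big(\frac1{\la\tau'\ra^{1+2\sigma}}+\frac1{T\la\tau'/T\ra^2}+\frac{v}{\la\tau'\ra(1+v^2)}\Big)d\tau'.
\]
The functions $\cM_1$, $k\pa_k\cM_1$ and $\la\tau\ra\pa_\tau\cM_1$ are bounded. For large $C_1$ the lemma follows, because $C\min(v,1)\le\frac c2v+\frac{C'v}{1+v^2}$ and $T^{-1}\lesssim\nu L^2+T^{-1}\la\tau/T\ra^{-2}$.
\end{proof}

\subsection{The inviscid nonlinear terms}
Let $\zeta_3=\zeta_1+\zeta_2$, and let a subscript on a weight denote evaluation at the corresponding frequency. Since $|A_h\hat q|\le|F|+|Z|$, the brackets, $qh_x$ and $(qB)_x$ are governed respectively by
\[
\mathfrak s_1=\frac{|\xi_1\times\xi_2|A_{B,3}}{A_{f,1}A_{h,2}},\qquad
\mathfrak s_2=\frac{|k_2|A_{h,3}}{A_{h,1}A_{h,2}},\qquad
\mathfrak s_3=\frac{|k_3|A_{B,3}}{A_{h,1}A_{B,2}} .
\]
Label one of the two inputs ``lo'' and the other ``hi''. The choice is arbitrary. Let $\varpi\gtrsim\la k\ra+L/T$ be any weight. We write $U\preceq U'$ if $U\lesssim\varpi_\lo^{C_*}U'$ with an absolute exponent $C_*$. The index $N$ is chosen much larger than all the exponents $C_*$ that occur. Put
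\[
\cR=k_+L^{-a}(L+T)^{-b}\le1,\qquad \mathsf k=k_{+,\hi},\qquad l=L_\lo,\qquad M=\min(L_\hi,L_3).
\]

\begin{lemma}\label{lsym}
We always have $\mathfrak s_1\preceq T^a$. If $k_3\ne0$, then
\begin{equation}\label{sym1}
\mathfrak s_j\preceq T^a(\cR_1+\cR_2+\cR_3),\qquad j=1,2,3,
\end{equation}
except possibly when $j\in\{2,3\}$, $\lo=1$ and $M\ge10l$. In that case
\begin{equation}\label{sym2}
\mathfrak s_j\preceq\mathsf k\,l^{-b}\preceq T^a\,\mathsf k\,\cR_\lo .
\end{equation}
\end{lemma}

\begin{proof}
Let $M'=\max(L_\hi,L_3)$. From the definitions,
\[
k_{+,3}\preceq\mathsf k\preceq k_{+,3},\qquad l\preceq\lambda_\lo\le T,\qquad |\xi_\lo|\le\min(l,2M'),\qquad \frac{\lambda_3}{\lambda_\hi}\preceq\max\Big(1,\frac{L_3}{L_\hi}\Big).
\]
We use the following consequences, in which $0\le e\le2\sigma$:
\begin{align}
l^{-b-e}T^e&\preceq l^{-a}T^{2\sigma}\preceq T^a\cR_\lo,\label{i1}\\
L_3^{-a}L_\hi^{-b}\big(1+(\lambda_3/\lambda_\hi)^p\big)&\preceq M^{-a}M'^{-b},\label{i2}\\
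\mathsf k|\xi_\lo|^{a-e}T^eM^{-a}M'^{-b}&\preceq\mathsf kT^aM^{-a}(M+T)^{-b}\preceq T^a(\cR_\hi+\cR_3).\label{i3}
\end{align}
For \eqref{i2} use $p\le a-b$. For \eqref{i3}, note that $M'\gtrsim M+|\xi_\lo|$ and that $x^{a-e}(M+x)^{-b}$ increases with $x$.

\emph{The bracket.} Let $k_3\ne0$. Since $\xi_\lo\times\xi_\hi=\xi_\lo\times\xi_3$, we have $|\xi_1\times\xi_2|\preceq\mathsf k|\xi_\lo|+M$. By \eqref{i2},
\[
\mathfrak s_1\preceq(\mathsf k|\xi_\lo|+M)\,l^{-b-e}T^eM^{-a}M'^{-b},
\]
with $e=0$ if $\lo=2$ and $e=p$ if $\lo=1$. Now \eqref{sym1} follows from \eqref{i1} and \eqref{i3}.

If $k_3=0$, then $|\xi_1\times\xi_2|=|k_\lo||\xi_3|$, $\mathsf k\preceq1$ and $L_3\preceq L_\hi+T$. Hence $\mathfrak s_1\preceq(L_3/L_\hi)^bT^p\preceq T^a$.

\emph{Transport, $\lo=2$.} Since $L_3\le L_\hi+l$,
\[
\mathfrak s_2\preceq l^{-b}+L_\hi^{-b}\one_{L_\hi\le l}\preceq T^a(\cR_\lo+\cR_\hi).
\]
Also $A_{B,\lo}^{-1}\preceq|\xi_\lo|^{a-p}$, so \eqref{i2} and \eqref{i3} with $e=p$ bound $\mathfrak s_3$.

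\emph{Transport, $\lo=1$.} Both $A_{h,3}/A_{h,\hi}$ and $A_{B,3}/A_{B,\hi}$ are $\preceq(1+l/M)^a$. Indeed, the second ratio is $\preceq1$ if $L_3\ge L_\hi$, and $\preceq(|\xi_\hi|/L_3)^a$ otherwise. Thus $\mathfrak s_2+\mathfrak s_3\preceq\mathsf kl^{-b}(1+l/M)^a$. If $M\ge10l$, this gives \eqref{sym2}. If $M<10l$, it is $\preceq\mathsf kT^{2\sigma}M^{-a}\preceq T^a(\cR_\hi+\cR_3)$.
\end{proof}

\subsection{The dissipative nonlinear terms}
Recall that $K=|\xi|+T$, and let
\[
\Psi=(|\xi|+T\one_{k\ne0})K^{-b}|Z|\le K^a|Z|.
\]
Consider a monomial of degree $j$ in one of the $\Phi_i$, with input frequencies $\zeta_1,\dots,\zeta_j$ and output frequency $\zeta$. Put $\Psi_i=\Psi(\zeta_i)$ for a factor $\nabla h$ or $B$, and $\Psi_i=T^p|\hat\bc(\zeta_i)|$ for a factor $\bc$. Label any one factor other than $\bc$ as ``hi''.

\begin{lemma}\label{lvisc}
The contribution of the monomial to $|\cN|$ is bounded by the convolution integral of
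\begin{equation}\label{v1}
C^j\nu K_\hi^{1+b}\Psi_\hi\prod_{i\ne\hi}\varpi_i^{C_*}\Psi_i .
\end{equation}
If all the other factors are $\bc$, it is also bounded by that of
\begin{equation}\label{v2}
C^j\nu T^p\la\xi\ra|\xi_\hi||Z(\zeta_\hi)|\prod_{i\ne\hi}\la\eta_i\ra^{C_*}|\hat\bc(\zeta_i)| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\lambda=\min(K/k_+,T)$, so that $\lambda\le\tilde\lambda\le\lambda K/L$. Since $p\le a$,
\[
|\widehat{\nabla h}|+\tilde\lambda^p|\hat B|\lesssim\Psi.
\]
In $\cN$, the terms $\hat\Phi_0,\hat\Phi_1$ carry a weight at most $\nu K^{1+b}$, and $\hat\Phi_2$ carries a weight at most $\nu K^b\tilde\lambda^p$. Up to factors $\prod_{i\ne\hi}C\varpi_i^{C_*}$, we have $K\sim K_\hi$, and also $K_i\lesssim K_\hi$ and $\tilde\lambda\lesssim\tilde\lambda_i$ for every $i$. So the extra derivative in $\Phi_2$ costs $K_\hi$. If $p\ne0$, Lemma \ref{lsys} provides a factor $B$ or $\bc$, which absorbs $\tilde\lambda^p$. This proves \eqref{v1}.

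For \eqref{v2}, use $|\widehat{\nabla h}|+|\hat B|\lesssim|\xi|L^{-b}|Z|$, and note that multiplication by $\bc$ does not change $k$.
\end{proof}

\section{Energy estimate}

In this section we prove Proposition \ref{p1}. Norms without a subscript are in $L^2_\zeta$. Take $\varpi=\la\zeta\ra(1+\one_{k\ne0}t/T)$. The weight $W$ satisfies
\begin{equation}\label{W}
W_3\lesssim W_1+W_2,\qquad \|\varpi^{C_*}U\|_{L^1}\lesssim\|WU\| .
\end{equation}
Unless stated otherwise, ``hi'' is the input with the largest $W$. Define the bounded functions
\[
\Theta(x)=\frac1\Lambda\int_0^x\frac{dx'}{\la x'\ra\la x'/T\ra},\qquad \cM_2=\Theta(t)+\sum_{j\ne0}\la k-j\ra^{-2}\Theta(t-\eta/j),
\]
and the rate
\[
\Upsilon=\frac1T+\frac1{\la t\ra}+\sum_{j\ne0}\frac{\la k-j\ra^{-2}}{\la t-\eta/j\ra}\sim\frac1T+\Lambda\pa_t\cM_2 .
\]
We have $\cR\lesssim\Upsilon\lesssim1$, $\Upsilon_3\preceq\Upsilon_\hi\preceq\Upsilon_3$ and $\cR_\lo\preceq l^{-1}\preceq\Upsilon_\hi$. So \eqref{sym1} implies $\mathfrak s_j\preceq T^a\Upsilon_\hi$. Set
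\[
E^2=\sum_k\int W^2e^{-\cM_2}\mathbf HZ\cdot\bar Z\,d\eta,\qquad \cD=\big\|(\nu|\xi|^2+T^{-1}\one_{k\ne0}+\pa_t\cM_2)^{1/2}W\chi Z\big\| .
\]
For small $c_0$, Lemma \ref{lH} gives
\begin{equation}\label{en}
\frac d{dt}E^2+c\cD^2\le2\operatorname{Re}\sum_k\int W^2e^{-\cM_2}\mathbf H\cN\cdot\bar Z\,d\eta .
\end{equation}

\textbf{Step 1: a bilinear estimate.} Let $[U]=\|(\Lambda\pa_t\cM_2+T^{-1}\one_{k\ne0})^{1/2}WU\|$. Then
\[
[Z]+\|\Upsilon^{1/2}W\chi Z\one_{k\ne0}\|\lesssim\Lambda^{1/2}\cD.
\]
Let $\mathfrak s(U,U')$ be a convolution whose symbol vanishes for $k_1=k_2=0$ and is $\preceq T^a\Upsilon_\hi^j$, where $j\in\{0,1\}$. We claim that
\begin{equation}\label{bil}
\|\Upsilon^{\frac12-j}W\mathfrak s(U,U')\|\lesssim T^a\big([U]\,\|WU'\|+\|WU\|\,[U']\big).
\end{equation}
Suppose that $U$ is the high input. By \eqref{W} and Young's inequality, its contribution is at most $CT^a\|\Upsilon^{1/2}WU\|\,\|\varpi^{C_*}U'\|_{L^1}$. Here $\|\Upsilon^{1/2}WU\|\lesssim[U]+T^{-1/2}\|WU\one_{k=0}\|$. The zero mode of $U$ meets only $U'\one_{k\ne0}$, and $\|WU'\one_{k\ne0}\|\le T^{1/2}[U']$. This proves \eqref{bil}. In the same way $\|W\mathfrak s(U,U')\|\lesssim T^a\|WU\|\,\|WU'\|$.

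A product $\bc\,\pa_x\phi$ has symbol $|k|A_{B,3}/A_{h,1}\lesssim\la\eta_2\ra T^p\la\tau_1\ra^{-1}$, where $\eta_2$ is the frequency of $\bc$. Also $W_3\lesssim\la\eta_2\ra^NW_1$. By \eqref{bg},
\begin{equation}\label{bil2}
\|\Upsilon^{-1/2}WA_B\widehat{\bc\,\pa_x\phi}\|\lesssim\epsilon T^a[A_h\hat\phi].
\end{equation}

\textbf{Step 2: the elliptic system.} Write $F=F_{lin}+F_{nl}$, with $F_{lin}$ given by \eqref{linell}. Then $|F_{lin}|\lesssim|Z|$, because $\lambda^p\le\la\tau\ra$ for $k\neq0$. Moreover $|F_{nl}|\le A_B|\hat{\mathcal Q}|$, with $\mathcal Q$ as in Section 2.3. We use $\mathfrak s_1\preceq T^a$ and Step 1. Since $T^a(E+\epsilon)$ is small, the terms containing $F$ can be absorbed, and
\[
\|WF\|\lesssim E,\qquad [F]\lesssim[Z]\lesssim\Lambda^{1/2}\cD .
\]
Now \eqref{sym1}, \eqref{bil} with $j=1$, and \eqref{bil2} give
\[
\|\Upsilon^{-1/2}WF_{nl}\one_{k\ne0}\|\lesssim T^a(E+\epsilon)\Lambda^{1/2}\cD .
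\]
The nonlinear parts of $w$ and $-bf_x$ contribute $O(|F_{nl}|)$ to $\cN$ for $k\ne0$. The terms $a\beta_Yq_x+\gamma^2r_Yh_x$ are covered by \eqref{bil2}. Bounding one factor $\chi$ by $\chi_*$, we see that all these terms contribute to \eqref{en} at most
\begin{equation}\label{goal}
C\Lambda\chi_*T^a(E+\epsilon)\cD^2 .
\end{equation}

\textbf{Step 3: transport.} Let $\zeta_1$ be the frequency of $q$, and let
\[
\mathcal C=\big\{\min(|k_2|,|k_3|)\ge10\la\zeta_1\ra,\ \ \min(L_2,L_3)\ge10L_1\big\}.
\]
Outside $\mathcal C$, either \eqref{sym1} holds, or \eqref{sym2} holds with $\mathsf k\preceq1$. So \eqref{bil} gives the bound \eqref{goal}.

In $\mathcal C$ we put $\lo=1$. Replace the factors $k_2$ in $qh_x$ and $k_3$ in $(qB)_x$ by $\bar k=(k_2+k_3)/2$. The error has symbol $\preceq l^{-b}\preceq T^a\Upsilon_\hi$, and is treated as before. Let $\mathbf A$ be the Hermitian matrix of the form $W^2e^{-\cM_2}\mathbf HZ\cdot\bar Z$ in the variables $U=(\hat h,\hat B)$. Since $q$ is real, exchanging $\zeta_2$ and $\zeta_3$ turns the main term into a constant multiple of
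\[
\operatorname{Re}\iint_{\mathcal C}i\bar k\,\hat q(\zeta_1)\,(\mathbf A_3-\mathbf A_2)U(\zeta_2)\cdot\overline{U(\zeta_3)} .
\]
On the segment from $\zeta_2$ to $\zeta_3$, each of $|k|$, $L$, $\la\tau\ra$ and $\la\zeta\ra$ varies by a bounded factor. Moreover,
\[
\frac{|\zeta_1|}{\mathsf k}+\frac{|\tau_3-\tau_2|}{\la\tau_2\ra}\preceq\frac1{\mathsf k}\Big(1+\frac l{\la\tau_2\ra}\Big)\preceq\frac{l\,\Upsilon_\hi}{\mathsf k}.
\]
This bounds the relative variations of $W$, $A_h$, $A_B$ and, by Lemma \ref{lH}, of $\mathbf H$.

For $\cM_2$, compare the terms with $j=k_2+j'$ and $j=k_3+j'$. Those with $|j'|>\mathsf k/2$ sum to $O(1/\mathsf k)$. For the others, the arguments $x_i=t-\eta_i/(k_i+j')$ satisfy $|x_3-x_2|\lesssim(l+|k_1||x_2|)/\mathsf k$. Since $\Theta$ is bounded and $|\Theta'(x)|\le\la x\ra^{-1}$, we have $|\Theta(x_3)-\Theta(x_2)|\lesssim|x_3-x_2|/\la x_2\ra$. Summing in $j'$ shows that the variation of $\cM_2$ is also $\preceq l\Upsilon_\hi/\mathsf k$.

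The symmetrized term therefore has symbol $\preceq\mathsf kl^{-b}\cdot l\Upsilon_\hi/\mathsf k\preceq T^a\Upsilon_\hi$, and it is bounded by \eqref{goal}.

\textbf{Step 4: dissipative terms.} From $\nu T^2=T^{-1}$ and \eqref{W},
\begin{gather*}
\nu^{1/2}\|KW\chi Z\|\lesssim\cD+T^{-1/2}E,\qquad \nu^{1/2}\|K^bW\Psi\|\lesssim\cD,\\
\|\varpi^{C_*}\Psi\|_{L^1}\lesssim T^a\min(E,T^{1/2}\cD).
\end{gather*}
In each monomial, let ``hi'' be the factor with the largest $W$ among those other than $\bc$. The factors $\bc$ absorb their share of $W$ by \eqref{bg}.

Suppose that at least two factors differ from $\bc$. We use \eqref{v1} and move one power of $K_\hi$ to the output. The series in $j$ converges because $T^a(E+\epsilon)$ is small, and its contribution to \eqref{en} is
\[
\lesssim\chi_*(\cD+T^{-1/2}E)\,\cD\,T^a\min(E,T^{1/2}\cD)\lesssim\chi_*T^aE\cD^2 .
\]
For the remaining monomials, \eqref{v2} and $\chi_*T^p=T^{2\sigma}$ give the bound
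\[
CT^{2\sigma}\mathfrak c\,\cD(\cD+\nu^{1/2}E)\le\big(\tfrac c4+CT^{2\sigma}\epsilon\big)\cD^2+C\nu T^{4\sigma}\mathfrak c^2E^2 .
\]
Since $\Lambda\chi_*T^a(E+\epsilon)\le c_1$, all multiples of $\cD^2$ are absorbed in \eqref{en} when $c_1$ is small. This proves Proposition \ref{p1}. \qed

\section{Solutions that are analytic in $x$}

In this section we prove Proposition \ref{p2}. The weight $\varpi=\varpi_0$ of \eqref{wX} is subadditive, and $\varpi_0\gtrsim\la k\ra+L/T$ for $t\le T$. Let ``hi'' be the input with the largest $\varpi_0$. Put $\|\cN\|_{X'}=\|\varpi_0^N\cA\chi\cN\|_{L^1_{t,\zeta}}$. Apply Lemma \ref{lH} at each frequency, and use $\pa_t\cA=-|k|\Upsilon_0\cA$ and $\nu T^3=1$. This gives
\begin{equation}\label{duh}
\|Z\|_X\lesssim\|Z\|_{in}+\|\cN\|_{X'} .
\end{equation}

Let $\mathcal K=1+\chi_*g^{-2}$. For $\zeta=\zeta_1+\dots+\zeta_j$ we have
\begin{equation}\label{sub}
(\cA\chi)(\zeta)\le\mathcal K\prod_i(\cA\chi)(\zeta_i).
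\end{equation}
Indeed, if two of the $k_i$ have opposite signs, then $|k|\le\sum|k_i|-2$ and we gain $g^{-2}$. If some $k_i=0$, then $\chi_i=\chi_*$. In the remaining case $\tau$ is a convex combination of the $\tau_i$, so $\chi\le\max_i\chi_i$.

By \eqref{sub} and $\mathfrak s_1\preceq T^a$, the bracket maps $X\times X$ to $X$ with norm $O(\mathcal KT^a)$. A Neumann series therefore solves \eqref{ell} for $F$ as a power series in $Z$.

Next we integrate the symbols in time. We have
\[
\cR\le k_+T^{-b}L^{-a}\one_{L\le T}+k_+T^{-1},
\]
and the first term has a bounded integral over $[0,T]$. Also $\cR_\lo\preceq\Upsilon_0(t)$. For $k_\lo\neq0$ this follows by choosing $j=k_\lo$ in \eqref{wX}, with $j'\eta_0$ nearest to $\eta_\lo$. For $k_\lo=0$ it follows from $\Upsilon_0\gtrsim T^{-1}$. So for $k_3\ne0$, Lemma \ref{lsym} yields
\[
\int_0^T\mathfrak s_j|U_\hi||U_\lo|\,dt\preceq T^a\Big(\sup_t|U_\hi|+\int_0^T\mathsf k\Upsilon_0|U_\hi|\,dt\Big)\sup_t|U_\lo| .
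\]
This controls all inviscid terms in $X'$. For the dissipative terms we use \eqref{v1}, with $K_\hi^{1+b}\Psi_\hi\le K_\hi^2|Z(\zeta_\hi)|$ and $\Psi_i\lesssim T^a\varpi_i|Z(\zeta_i)|$.

Altogether $\cN=\sum_{j\ge2}\cN_j$ and $F_{nl}=\sum_{j\ge2}F_j$, with $j$-linear maps satisfying
\begin{equation}\label{multi}
\|\cN_j(U_1,\dots,U_j)\|_{X'}+\|F_j(U_1,\dots,U_j)\|_X\le(C\mathcal KT^a)^{j-1}\prod_i\|U_i\|_X .
\end{equation}
If $\chi$ is omitted from the norms on the left, the same proof gives \eqref{multi} with $\mathcal K$ replaced by $1$. The contraction principle, with \eqref{duh} and \eqref{multi}, gives the solution, its bounds and its holomorphic dependence on the data.

It remains to identify this solution with the transform of the Sobolev solution of \eqref{eq}. Suppose that they agree up to a time $t_1<T$. Then $\nabla h(t_1)$ is small, so the coordinates extend beyond $t_1$. On a short interval $[t_1,t_1+\ell]$, use the norm of $X$ without $\cA\chi$. Both solutions have norm $O(R)$ there, and \eqref{duh} still holds. In the equation for their difference, the dissipative terms have Lipschitz constant $O(T^aR)=O(c_2)$. The inviscid terms lose at most one derivative, so their Lipschitz constant is at most $C_\nu\ell^{1/2}$. For small $\ell$ the difference vanishes. \qed

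\section{The echo chain}

In this section we prove Proposition \ref{p3}. Now $\Pr\ne1$, $p=0$ and $\nu\eta_0^3=\iota^3$. Constants may depend on $n$. The symbol $O(\cdot)$ is uniform in $\iota$, while $O_\iota(\cdot)$ need not be. By $o(1)$ we mean a quantity that tends to zero as $\nu\to0$ with $\iota$ fixed. Put $\cG=\eta_0^{a+2\sigma}=\iota^{a+2\sigma}\nu^{-\alpha}$.

\subsection{Passage through a critical time}
Without dissipation, the coefficients of \eqref{lin} are positive and integrable in $\tau$. Every inviscid solution therefore has a limit $\mathfrak a=Z_1(+\infty)$. Let $Z^\star(\tau)$ be the inviscid solution with $(Z_1,\tilde Z)\to(0,1)$ as $\tau\to-\infty$. Both of its components are positive, and so is its limit $\mathfrak a^\star$.

\begin{lemma}\label{lasy}
Let $1\le|k|\le n$, and let $Z$ solve \eqref{lin}. Let $S\le2\eta_0$, with $S\to\infty$ as $\nu\to0$, and put $\vartheta=\kappa k^2S^3/(3+2\sigma)=O(\iota^3)$.

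(1) Suppose $|Z(\tau_0)|\le1$ for some $|\tau_0|\le1$. Let $\mathfrak a$ be the limit of the inviscid solution with the same value at $\tau_0$. Then
\[
Z_1(S)=\mathfrak a+O(\iota^3)+o(1),\qquad Z_2(S)=-\vartheta\,\mathfrak a+O(\iota^6)+o(1).
\]

(2) Suppose $Z(-S)=S^{-2\sigma}(d_1,d_2)$ with $|d_1|,|d_2|\le1$. Then
\[
Z(0)=\big[(1+O(\iota^3))d_2+(\vartheta+O(\iota^6))d_1\big]Z^\star(0)+o(1).
\]
\end{lemma}

\begin{proof}
On these intervals $\int\nu L^2\,d\tau=O(\iota^3)$.

(1) By Lemma \ref{lH} and Duhamel's formula, $Z$ differs from the inviscid solution by $O(\iota^3)$. So $Z_1-\mathfrak a$ and $Z_2$ are $O(\iota^3+\la\tau\ra^{-2\sigma})$. Insert this in the second equation of \eqref{lin}, integrate up to $S$, and divide by $\la S\ra^{2\sigma}$.

(2) Lemma \ref{lH} gives $|\tilde Z|+\la\tau\ra^{2\sigma}|Z_1|\lesssim1$ on $[-S,0]$. By linearity it suffices to treat the two basis vectors. On $[-S,-\sqrt S]$, the second equation gives $\tilde Z=d_2+O(\iota^3)+o(1)$. If $d_2=0$, the first equation then gives
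\[
Z_1=S^{-2\sigma}d_1+(O(\iota^3)+o(1))\la\tau\ra^{-2\sigma}.
\]
Returning to the second equation, we get $\tilde Z(-\sqrt S)=\vartheta d_1+O(\iota^6)+o(1)$ in this case. In both cases $Z_1(-\sqrt S)=o(1)$, and on $[-\sqrt S,0]$ the dissipative terms have integral $o(1)$. Hence $Z(0)=\tilde Z(-\sqrt S)Z^\star(0)+o(1)$.
\end{proof}

\subsection{The Taylor coefficients}
For $j\le n-4$, let $\Pi^{[j]}$ and $Z^{[j]}$ be the coefficients of $z_1^j$ and $z_1^jz_3$ in $Z$. They are supported in $\{k=-j,\ |\eta|\le j\}$ and $\{k=n-j,\ |\eta-\eta_0|\le j+1\}$ respectively. They do not depend on $g$, so we take $g=1$.

On the support of $\Pi^{[j]}$ we have $\chi\sim1$. Use \eqref{duh} and the version of \eqref{multi} without $\chi$. By induction,
\begin{equation}\label{coef}
\|\Pi^{[j]}\|_X=O_\iota(T^{a(j-1)}),\qquad \|Z^{[j]}\|_X=O_\iota(\cG^j),\qquad \|\cN^{[j]}\|_{L^1_{t,\eta}}=O_\iota(T^{-2\sigma}\cG^j),
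\end{equation}
where $\cN^{[j]}$ is the forcing in the equation for $Z^{[j]}$. The coefficient of $z_1^jz_3$ in $F_{nl}$ obeys the last bound in $L^1_\eta L^\infty_t$.

Each term of $\cN^{[j]}$ contains exactly one factor $Z^{[i]}$, with $i<j$. The terms with $i\le j-2$ are $O_\iota(T^{-4\sigma}\cG^j)$, so they contribute $o(\cG^j)$ to $Z^{[j]}$. Only the bilinear interaction of $Z^{[j-1]}$ with $\Pi^{[1]}$ remains.

\begin{lemma}\label{lchain}
For $0\le j\le n-4$ there are a constant $C_j\ne0$ and a continuous function $\psi_j\ge0$, $\psi_j\not\equiv0$, both independent of $\nu$ and $\iota$, such that
\[
Z^{[j]}\big|_{t=\eta/(n-j)}=C_j(\iota^3\cG)^j\big[(1+O(\iota^3))\psi_j(\eta-\eta_0)Z^\star(0)+o(1)\big].
\]
The error $o(1)$ is measured in $L^1_\eta$.
\end{lemma}

\begin{proof}
For $j=0$, apply Lemma \ref{lasy}(2) to \eqref{data}, noting that $2\sigma-a+b=0$. This gives the claim with $\psi_0=\hat\phi$.

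Let $j\ge1$ and $k=n-j+1\ge5$. The interacting wave numbers are $k_1=k$, $k_2=-1$ and $k_3=k-1$. Up to $O(1)$, their critical times are $t_1=\eta_0/k$, $t_2=0$ and $t_3=\eta_0/(k-1)$.

\emph{Reduction to $t_1<t<t_3$.} For $p=0$ and nonzero wave numbers, the symbols do not depend on $T$. We may therefore use Lemmas \ref{lsym} and \ref{lvisc} with $\eta_0$ in place of $T$. For $t\le\eta_0$, they bound the symbol of the bilinear interaction by
\[
C\eta_0^{2\sigma}\sum_{i=1}^3\la t-t_i\ra^{-a}.
\]
By Lemma \ref{lH}, the propagator from time $t$ to the critical time of the output is $O(\eta_0^{2\sigma})$. Since $4\sigma+1-a=a+2\sigma$, the product of these two bounds, times $dt$, is at most $\cG$ times a fixed integrable density in the variable $t/\eta_0$. By \eqref{coef} and dominated convergence, we may evaluate Duhamel's integrand at fixed $t/\eta_0$, away from the critical times.

For $t<t_1$ the weight $\chi$ of $Z^{[j-1]}$ tends to infinity. These times therefore contribute $o(\cG^j)$.

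\emph{The two inputs.} Let $t_1<t<t_3$. Up to $O(1)$,
\[
m_1=-xt,\qquad m_2=t,\qquad m_3=(1-x)t,\qquad\text{where } x=k-\eta_0/t\in(0,1).
\]
After its critical time $Z^{[j-1]}$ has $\chi=1$. By \eqref{coef}, it then solves the homogeneous equation up to an error $o(\cG^{j-1})$. The coefficient $\Pi^{[1]}$ solves the homogeneous equation exactly. By positivity, its inviscid limit $\psi(\eta)$ is at least its initial size, which is a positive multiple of $\la\eta\ra^b\hat\phi(\eta)$.

Apply Lemma \ref{lasy}(1) to both inputs. Factor out the amplitudes $C_{j-1}(\iota^3\cG)^{j-1}\mathfrak a^\star\psi_{j-1}(\eta_1-\eta_0)$ and $\psi(\eta_2)$. Up to errors that are $o(1)$ in the variables $Z$, what remains is
\begin{equation}\label{inp}
\hat h_i=(1+O(\iota^3))|m_i|^{-b},\qquad \hat B_i=\Big(\frac{i\kappa m_i^4}{(3+2\sigma)k_i}+O(\iota^6|m_i|)\Big)\hat h_i,\qquad i=1,2.
\end{equation}
By \eqref{linell}, $\hat f_i=(O(\iota^3)+o(1))\hat h_i$ and $\hat w_i=o(1)\hat h_i$.

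\emph{The forcing.} Let $(N_h,N_B)$ be the Fourier transform of the bilinear forcing in \eqref{sys}. To leading order, Lemma \ref{lasy}(2) says that its effect at the critical time is $Z^\star(0)$ times
\begin{equation}\label{adj}
i\,k_3^{-2\sigma}m_3^{-b}\Big(N_B-\frac{i\kappa m_3^4}{(3+2\sigma)k_3}N_h\Big).
\end{equation}
In the normalization of $Z$, the coefficient of $N_h$ is $O(\iota^3)$. So we need $N_h$ to order $1$ and $N_B$ to order $\iota^3$.

In the first equation of \eqref{sys}, the only term of order $1$ is $-ahh_x$. In the second, $(fB)_x$ and the dissipative terms containing $B$ are $O(\iota^6)$. The nonlinear part of $f_x$ gains a factor $\la\tau_3\ra^{-1}$ and is $o(1)$. This leaves $-a(hB)_x$ and the quadratic part of $-\kappa\pa_Y\Delta_EY$ in \eqref{viscB}. Terms with $x$ derivatives in $\Delta_EY$ are $o(1)$, and the rest is $-h_{YY}/J^3$. So this quadratic part is $-\frac32\kappa\pa_Y^2(h_Y^2)$. To leading order, and up to the convolution constant,
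\[
N_h=-iak_3\hat h_1\hat h_2,\qquad N_B=-iak_3(\hat h_1\hat B_2+\hat h_2\hat B_1)-3\kappa m_1m_2m_3^2\hat h_1\hat h_2 .
\]
With \eqref{inp}, the expression \eqref{adj} becomes
\begin{align*}
&i\kappa k_3^{-2\sigma}|m_1m_2m_3|^{-b}\Big[\frac a{3+2\sigma}\Big(k_3\Big(\frac{m_1^4}{k_1}+\frac{m_2^4}{k_2}\Big)-m_3^4\Big)-3m_1m_2m_3^2\Big]\\
&\qquad=i\kappa k_3^{-2\sigma}\,t^{4-3b}\big(x(1-x)\big)^{-b}\,\mathcal P_k(x),
\end{align*}
where
\[
\mathcal P_k(x)=\frac a{3+2\sigma}\Big(\frac{k-1}kx^4-(k-1)-(1-x)^4\Big)+3x(1-x)^2 .
\]

\emph{The echo does not vanish.} We have $\frac a{3+2\sigma}\ge\frac16$ and $3x(1-x)^2\le\frac49$. Hence
\[
\mathcal P_k(x)\le-\frac{k-2}6+\frac49\le-\frac1{18}\qquad\text{for } k\ge5 .
\]
The integral over $(t_1,t_3)$ is therefore a nonzero constant times $\kappa\eta_0^{5-3b}=(\kappa/\nu)\,\iota^3\cG$. Here $\kappa/\nu=b(\Pr^{-1}-1)\ne0$. The omitted terms contribute $O(\iota^6\cG)+o(\cG)$ times the amplitudes. Since $\psi_{j-1}$ and $\psi$ are nonnegative, relative errors are preserved by convolution. The claim follows with $\psi_j=\psi_{j-1}*\psi$.
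\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
Take $j=n-4$, and fix $\iota$ so small that the error $O(\iota^3)$ in Lemma \ref{lchain} is at most $\frac12$. On the support of $Z^{[j]}$, the time $t_*$ corresponds to $\tau\in[-n/2,0]$. On this bounded interval the dissipation is $o(1)$, and the forcing is $o(\cG^j)$ by \eqref{coef}. So the formula of Lemma \ref{lchain} holds at $t_*$, with $Z^\star(\tau)$ in place of $Z^\star(0)$.

The contribution of $F_{nl}$ is $o(\cG^j)$. By \eqref{linell},
\[
\hat w^*=L^{-b}\Big(-\frac{b\tau}{\la\tau\ra^2}Z_1^{[j]}+\frac1{\la\tau\ra}Z_2^{[j]}\Big)+o(\cG^j)\quad\text{in }L^1_\eta.
\]
Since $\tau\le0$ and $Z^\star$ has positive components, the two terms do not cancel. Thus $\|\hat w^*(t_*)\|_{L^1}\gtrsim\cG^{n-4}\gtrsim\nu^{-(n-4)\alpha}$ for small $\nu$.
\end{proof}

\end{document}
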